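\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\F}{{\cal F}}
\newcommand{\K}{{\cal K}}
\newcommand{\M}{{\cal M}}
\newcommand{\Z}{{\cal Z}}
\newcommand{\D}{{\cal D}}
\newcommand{\Q}{{\cal Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\ }
\begin{document}

\begin{center}
{\Large\bf Markov solutions of constrained control problems in continuous time and Kellerer's theorem in every dimension}

\bigskip Claude. Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We consider continuous-time controlled processes with Borel state and action spaces, described by a martingale problem. We prove that the state-action distributions of any such process are reproduced by a Markov policy together with a state process that is itself Markov. No continuity, compactness, non-degeneracy or uniqueness is assumed. For discounted problems with finitely many constraints and unbounded rewards, standard semicontinuity conditions then yield an optimal stationary policy with a Markov state process. The proof rests on a selection theorem: a non-empty, closed and equicontinuous set of laws with given marginals contains a Markov law whenever it is stable under concatenation. The same theorem shows that every family of distributions on $\R^d$ increasing in the convex order is the family of marginals of a Markov martingale, which Kellerer proved for $d=1$ in 1972. It also gives a Markov version of the superposition principle for Fokker--Planck equations.

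\section{Introduction}

This paper deals with constrained control of continuous-time processes on Borel spaces. The discrete-time theory is built on the fact that memory is useless. Any policy can be replaced by a Markov policy with the same state-action distributions (Derman and Strauch, 1966), and by a stationary policy with the same discounted occupancy measure (Borkar, 1988). Feinberg, Ja\'skiewicz and Nowak (2020) combined the latter fact with compactness of the set of strategic measures and obtained optimal stationary policies for constrained problems with unbounded rewards. Finer sufficient classes of policies were found by Feinberg and Piunovskiy (2019), Piunovskiy and Zhang (2023) and Dufour and Prieto-Rumeau (2025). In all these works a Markov policy automatically generates a Markov process.

In continuous time this last step breaks down. It is known that a controlled process can be mimicked by one whose control is a function of time and state, see Gy\"ongy (1986), Bhatt and Borkar (1996), Kurtz and Stockbridge (1998) and Brunick and Shreve (2013). However, the closed-loop equation may have many solutions, and the solution with the required marginals may still remember its past. The Markov property is available when the closed-loop problem is well posed, and jump processes are treated in Feinberg, Mandava and Shiryaev (2022). Without uniqueness, the general tool is the selection method of Krylov (1973), see also El Karoui, Nguyen and Jeanblanc-Picqu\'e (1987) and Borkar (1991). It produces extreme solutions. Therefore, it does not reach prescribed marginals, and it does not solve constrained problems, whose optima need not be extreme.

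We show that memory can be removed from the process as well as from the policy, in an arbitrary Borel model (Theorem 1). We then solve the constrained discounted problem by a stationary policy with a Markov state process. We also show that the transition law can be chosen time-homogeneous if a null set of times is disregarded (Theorem 3).

The same difficulty is at the heart of an old question on martingales. Kellerer (1972) proved that distributions on $\R$ increasing in the convex order are the marginals of a Markov martingale. In $\R^d$, a martingale exists by Strassen (1965) and Doob (1968), see also Hirsch and Roynette (2013), but these constructions do not give the Markov property in continuous time. Pammer, Robinson and Schachermayer (2022) obtained a strong Markov martingale after a Gaussian regularization of the marginals. Boubel and Juillet (2022) constructed Markov representations of solutions to the continuity equation on $\R$, and asked about higher dimensions. To our knowledge both questions have remained open for $d\ge2$. Theorem 4 and Corollary 2 answer them. The Markov property always refers to the natural filtration, as in Kellerer's theorem; Remark 2 explains why this is necessary.

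The idea of making a law Markov at finitely many times and passing to a limit in a compact set is due to Kellerer, and it was developed by Boubel and Juillet. Its weakness is that concatenation of laws is not jointly continuous, so that a limit of Markov laws need not be Markov. On the real line, joint continuity is recovered by using Lipschitz or monotone kernels. We use only separate continuity, within a minimal closed set that is stable under concatenation. This device is borrowed from the proof of the idempotent lemma of Ellis (1958). The new step is to show that, in such a set, the laws that are nearly Markov {\it at all times} are dense. Baire's theorem then gives a Markov law.

The model is introduced in Section 2. The selection theorem and the sufficiency of Markov processes are proved in Section 3. Section 4 is devoted to stationary optimal policies, and Section 5 to martingales and diffusions with given marginals. Examples and the limits of our results are discussed in Section 6.

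\section{The model}

A Borel space is a non-empty Borel subset of a complete separable metric space. We write $\Pr(Y)$ for the set of probability measures on a Borel space $Y$, $\nu(g)$ for $\int g\,d\nu$, and $\|g\|$ for the supremum norm. Put $I=\{1,\ldots,m\}$ and $I_0=I\cup\{0\}$. The model consists of the following objects.
\begin{enumerate}
\item[(i)] $S$ and $A$ are Borel {\it state} and {\it action spaces}.
\item[(ii)] $\mathbb{K}\subset S\times A$ is a Borel set containing the graph of a Borel map from $S$ to $A$. Its section $A(s)$ is the set of actions allowed in state $s$.
\item[(iii)] $\D$ is a family of bounded Borel functions on $S$. It contains a sequence $f_1,f_2,\ldots$ that separates points, together with the squares $f_k^2$.
\item[(iv)] The {\it generator} $G$ assigns to every $f\in\D$ a Borel function $Gf:\mathbb{K}\to\R$.
\item[(v)] $\mu\in\Pr(S)$ is the {\it initial distribution} and $\alpha>0$ is the {\it discount rate}.
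\item[(vi)] $r_i:\mathbb{K}\to\R\cup\{-\infty\}$, $i\in I_0$, are Borel {\it reward rates}.
\end{enumerate}

A {\it controlled process} is a progressively measurable process $(s_t,\pi_t)_{t\ge0}$ with values in $S\times\Pr(A)$, defined on some filtered probability space, with the following properties. The law of $s_0$ is $\mu$, and $\pi_t(A(s_t))=1$. For each $f\in\D$, the function
$$c_f(t):=E\int|Gf(s_t,a)|\,\pi_t(da)$$
is locally integrable, and
\begin{equation}\label{mp}
f(s_t)-\int_0^t\!\int Gf(s_v,a)\,\pi_v(da)\,dv
\end{equation}
is a martingale. We denote the law of $s_t$ by $\mu_t$. The {\it state-action distributions} and the {\it occupancy measure} are
$$\eta_t(B\times C):=E\big(1_B(s_t)\pi_t(C)\big),\qquad Q:=\alpha\int_0^\infty e^{-\alpha t}\eta_t\,dt.$$

A {\it Markov policy} is a Borel transition probability $\varphi(da|t,s)$ with $\varphi(A(s)|t,s)=1$. It is {\it stationary} if it does not depend on $t$. A controlled process is {\it driven by} $\varphi$ if $\pi_t=\varphi(\cdot|t,s_t)$. The state process is {\it Markov} if
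\begin{equation}\label{markov}
E\big(g(s_T)\mid s_u,\ u\le t\big)=E\big(g(s_T)\mid s_t\big)
\end{equation}
for all $0\le t\le T$ and all bounded Borel functions $g$. A process driven by a Markov policy may violate (\ref{markov}), see Example 1.

\head{Problem Statement.} Put $J_i(Q):=\int r_i\,dQ$ and fix $d_1,\ldots,d_m\in\R$. The problem is to find a controlled process whose occupancy measure solves
$$\mbox{(CP)}\qquad\mbox{maximize } J_0(Q)\quad\mbox{subject to } J_i(Q)\ge d_i,\quad i\in I.$$

Whenever we speak of (CP), we assume that some feasible $Q$ has $J_0(Q)>-\infty$. We also impose the following analogues of the conditions in Feinberg, Ja\'skiewicz and Nowak (2020), under which each $J_i$ is well defined and bounded from above.
\begin{enumerate}
\item[(A1)] There is a Borel function $w:S\to[1,\infty)$ with $r_i(s,a)\le w(s)$ on $\mathbb{K}$ for all $i\in I_0$.
\item[(A2)] $\lim_{l\to\infty}\sup_Q\int w1_{\{w\ge l\}}\,dQ=0$, where $Q$ runs over all occupancy measures.
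\end{enumerate}

\section{Sufficiency of Markov processes}

The main result of this section uses nothing beyond (i)--(v).

\head{Theorem 1} {\it For every controlled process there exist a Markov policy $\varphi$ and a controlled process driven by $\varphi$ whose state process is Markov, and which has the same $\mu_t$ for all $t$ and the same $\eta_t$ for almost all $t$. If the original process is driven by a Markov policy, then $\varphi$ may be taken to be that policy.}

\head{Corollary 1} {\it For any family of criteria of the form $\int_0^\infty\!\int r(t,s,a)\,\eta_t(ds\times da)\,dt$, every attainable performance vector is attained by a Markov policy with a Markov state process. In particular, this holds for the optimum of} (CP) {\it whenever it is attained.}

\head{Remark 1} The family in Corollary 1 may be infinite. Thus, the corollary covers several discount rates and constraints that prescribe the entire occupancy measure. Since all the $\mu_t$ are preserved, constraints on the state distributions at fixed times are covered as well.

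\subsection{Sets of laws that are stable under concatenation}

In this subsection $S$ is a Borel space with a metric $\rho\le1$, and $(\mu_t)_{t\ge0}$ is a family in $\Pr(S)$. Let $X_t$ be the coordinates on $S^{[0,\infty)}$. Put $\F_B:=\sigma(X_t,\,t\in B)$ and $\F_t:=\F_{[0,t]}$. Let $\M$ be the set of probability measures on $\F_{[0,\infty)}$ under which $X_t$ has law $\mu_t$ for each $t$.

A {\it product function} is a finite product $\psi=\prod_jg_j(X_{t_j})$, where the $g_j$ are bounded and Borel. We give $\M$ the coarsest topology in which $P\to E_P\psi$ is continuous for all product functions.

\head{Lemma 1} {\it The space $\M$ is compact and Hausdorff.}

\head{Proof} Product functions determine a law, so $\M$ is Hausdorff. Each $\mu_t$ is tight. By the theorems of Prokhorov, Tychonoff and Kolmogorov, $\M$ is compact for weak convergence of finite-dimensional distributions. Approximate each $g_j$ in $L^1(\mu_{t_j})$ by continuous functions bounded by $\|g_j\|$. Since the marginals are fixed, this approximates $E_P\psi$ uniformly in $P\in\M$. Hence our topology is coarser than a compact one. $\Box$

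\medskip
For $P,P'\in\M$ and $c\ge0$, the {\it concatenation} $R=P\otimes_cP'\in\M$ is defined by
\begin{equation}\label{cat}
E_R(\psi\psi')=\int_SE_P(\psi|X_c=s)\,E_{P'}(\psi'|X_c=s)\,\mu_c(ds)
\end{equation}
for bounded $\psi$ and $\psi'$ measurable with respect to $\F_c$ and $\F_{[c,\infty)}$, respectively. It exists by Kolmogorov's theorem. It agrees with $P$ on $\F_c$ and with $P'$ on $\F_{[c,\infty)}$. Testing against product functions shows that, for an integrable $\F_{[c,\infty)}$-measurable $Y$,
\begin{equation}\label{cond}
E_R(Y|\F_t)=E_{P'}(Y|\F_{[c,t]}),\qquad t\ge c.
\end{equation}
For fixed $P'$, the right side of (\ref{cat}) equals $E_P(\psi g(X_c))$ with a fixed bounded Borel $g$, and similarly for fixed $P$. Therefore, {\it $P\otimes_cP'$ is continuous in each of $P$ and $P'$ separately.}

A set $\K\subset\M$ is {\it stable} if $P\otimes_cP'\in\K$ for all $P,P'\in\K$ and $c\ge0$. It is {\it equicontinuous} if
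$$\lim_{u\to t}\ \sup_{P\in\K}E_P\,\rho(X_u,X_t)=0\qquad\mbox{for every } t\ge0.$$

\head{Theorem 2} {\it Every non-empty, closed, stable and equicontinuous set $\K\subset\M$ contains a law under which $(X_t)$ is Markov.}

\medskip
Fix such a set $\K$ for the rest of this subsection. A {\it test} is a pair $\theta=(T,g)$, where $T\ge0$ and $g$ is a bounded Borel function on $S$. For $t\le T$ put
$$N_\theta(P,t):=E_P\big[E_P(g(X_T)|\F_t)^2\big],\qquad n_\theta(P,t):=E_P\big[E_P(g(X_T)|X_t)^2\big],$$
and define the {\it defect}
$$\Delta_\theta(P,t):=N_\theta(P,t)-n_\theta(P,t)=E_P\Big[\big(E_P(g(X_T)|\F_t)-E_P(g(X_T)|X_t)\big)^2\Big].$$
Note that $\Delta_\theta(P,T)=0$. We set $\Delta_\theta(P,t):=0$ for $t>T$. For a finite list $\Theta$ of tests, possibly with repetitions, put
$$\Delta_\Theta:=\sum_{\theta\in\Theta}\Delta_\theta,\qquad e(\Theta):=\sum_{(T,g)\in\Theta}\mu_T(g^2).$$
Clearly $0\le\Delta_\Theta\le e(\Theta)$.

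\head{Lemma 2} {\it Let $\theta=(T,g)$ be a test.\\
$(a)$ $N_\theta(P,t)$ is lower semicontinuous in $P\in\K$, and it is non-decreasing and left-continuous in $t\in[0,T]$.\\
$(b)$ $n_\theta$ is jointly lower semicontinuous on $\K\times[0,T]$.}

\head{Proof} $(a)$ We have $N_\theta(P,t)=\sup_\psi E_P(2g(X_T)\psi-\psi^2)$, where $\psi$ runs over the linear combinations of $\F_t$-measurable product functions. Each term is continuous in $P$. Monotonicity in $t$ follows from Jensen's inequality. For $t>0$, $X_u\to X_t$ in probability as $u\uparrow t$. Hence $\F_t$ is generated by $\bigcup_{u<t}\F_u$ up to null sets, and martingale convergence gives left-continuity.

$(b)$ We have $n_\theta(P,t)=\sup_hE_P\big(2g(X_T)h(X_t)-h(X_t)^2\big)$, where $h$ runs over the bounded Lipschitz functions. Each term is continuous in $P$. By equicontinuity it is continuous in $t$ uniformly in $P\in\K$, and so it is jointly continuous. $\Box$

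\medskip
Given a list $\Theta$, a law $P'$ and a time $c$, define a list $\Theta[P',c]$ as follows. Keep every test with $T\le c$, and replace every test $(T,g)$ with $T>c$ by $(c,g')$, where $g'(s):=E_{P'}(g(X_T)|X_c=s)$.

\head{Lemma 3} {\it If $R=P\otimes_cP'$, then}
$$\Delta_\Theta(R,t)=\Delta_{\Theta[P',c]}(P,t)\quad\mbox{\it for } t\le c,\qquad
\Delta_\Theta(R,t)\le\Delta_\Theta(P',t)\quad\mbox{\it for } t>c.$$

\head{Proof} It is enough to consider one test $\theta=(T,g)$. If $T\le c$, both claims hold because $R=P$ on $\F_c$. Let $T>c$. By (\ref{cond}), $E_R(g(X_T)|\F_c)=g'(X_c)$, and the first claim follows from the tower property. For $c<t\le T$ we have $n_\theta(R,t)=n_\theta(P',t)$, while (\ref{cond}) and Jensen's inequality give $N_\theta(R,t)\le N_\theta(P',t)$. $\Box$

\medskip
For $\Z\subset\K$, a list $\Theta$ and $\epsilon>0$, let
$$\Z(\Theta,\epsilon):=\{R\in\Z:\ \Delta_\Theta(R,t)<\epsilon\ \mbox{ for all } t\ge0\}.$$
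The next lemma shows that finitely many concatenations make the defect small at all times at once.

\head{Lemma 4} {\it If $\Z\subset\K$ is non-empty and stable, then every set $\Z(\Theta,\epsilon)$ is non-empty.}

\head{Proof} Fix $P\in\Z$ and $\epsilon>0$. We prove the claim for all lists with $e(\Theta)<k\epsilon$ by induction on $k$. For $k=1$ we have $P\in\Z(\Theta,\epsilon)$.

Let $k>1$ and suppose that $P\notin\Z(\Theta,\epsilon)$. The set $\{t:\Delta_\Theta(P,t)\ge\epsilon\}$ is non-empty and bounded. Let $c$ be its supremum. By Lemma 2, each $N_\theta(P,\cdot)$ is non-decreasing and each $n_\theta(P,\cdot)$ is lower semicontinuous. Hence $\Delta_\Theta(P,\cdot)$ is upper semicontinuous from the left, and $\Delta_\Theta(P,c)\ge\epsilon$. For $\Theta':=\Theta[P,c]$ we obtain
$$e(\Theta)-e(\Theta')=\sum_{\theta=(T,g)\in\Theta,\ T>c}\big(\mu_T(g^2)-n_\theta(P,c)\big)\ge\Delta_\Theta(P,c)\ge\epsilon.$$
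By the induction hypothesis there is $R'\in\Z(\Theta',\epsilon)$. Lemma 3 and the choice of $c$ show that $R'\otimes_cP\in\Z(\Theta,\epsilon)$. $\Box$

\medskip
By Lemma 1, the intersection of a chain of non-empty closed stable subsets of $\K$ is again non-empty, closed and stable. Zorn's lemma gives a {\it minimal} set with these three properties. From now on $\Z$ denotes such a set.

\head{Lemma 5} {\it Every set $\Z(\Theta,\epsilon)$ is dense in $\Z$.}

\head{Proof} Let $\Z'$ be the intersection of the closures of all the sets $\Z(\Theta,\epsilon)$. Any two of these sets contain a third one, obtained by joining the lists and taking the smaller $\epsilon$. By Lemma 4 and compactness, $\Z'$ is a non-empty closed subset of $\Z$. It suffices to prove that $\Z'$ is stable, since minimality then gives $\Z'=\Z$.

Let $P_1,P_2\in\Z'$ and $c\ge0$, and let $U$ be an open neighborhood of $P_1\otimes_cP_2$. Fix $\Theta$ and $\epsilon$. By continuity in the second argument, there is $R_2\in\Z(\Theta,\epsilon)$ with $P_1\otimes_cR_2\in U$. Now put $\Theta':=\Theta[R_2,c]$. The law $P_1$ lies in the closure of $\Z(\Theta',\epsilon)$. By continuity in the first argument, there is $R_1\in\Z(\Theta',\epsilon)$ with $R_1\otimes_cR_2\in U$. By Lemma 3, $R_1\otimes_cR_2\in\Z(\Theta,\epsilon)$. Thus $P_1\otimes_cP_2\in\Z'$. $\Box$

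\head{Proof of Theorem 2} Fix a test $\theta=(T,g)$, a time $u\le T$ and $\epsilon>0$. Put
$$\underline n(P):=\min_{t\in[u,T]}n_\theta(P,t).$$
This function is lower semicontinuous by Lemma 2$(b)$ and compactness of $[u,T]$. We claim that the set
\begin{equation}\label{generic}
\{P\in\Z:\ \underline n(P)>N_\theta(P,u)-2\epsilon\}
\end{equation}
contains an open dense subset of $\Z$.

Let $U$ be non-empty and open in $\Z$, and let $\gamma:=\sup_{P\in U}N_\theta(P,u)$. By Lemma 2$(a)$, the set $\{P\in U:N_\theta(P,u)>\gamma-\epsilon\}$ is open and non-empty. By Lemma 5 it contains a law $R$ with $\Delta_\theta(R,t)<\epsilon$ for all $t$. For $t\in[u,T]$,
$$n_\theta(R,t)>N_\theta(R,t)-\epsilon\ge N_\theta(R,u)-\epsilon>\gamma-2\epsilon.$$
Therefore, $\{P\in U:\underline n(P)>\gamma-2\epsilon\}$ is a non-empty open set. It lies in (\ref{generic}) by the definition of $\gamma$. This proves the claim.

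Let $\cal G$ be a countable family of bounded Lipschitz functions that is closed under products and generates the Borel $\sigma$-algebra of $S$. The compact Hausdorff space $\Z$ is a Baire space. Hence some $P\in\Z$ belongs to (\ref{generic}) for all $g\in\cal G$ and all rational $u\le T$ and $\epsilon>0$. For these tests,
$$n_\theta(P,t)\ge N_\theta(P,u)\qquad\mbox{for every real } t\le T\mbox{ and every rational } u\le t.$$
Let $u\uparrow t$, or take $u=0$ if $t=0$. Lemma 2$(a)$ gives $\Delta_\theta(P,t)=0$. Thus
$$E_P(g(X_T)|\F_t)=E_P(g(X_T)|X_t)$$
for every $t$, all rational $T\ge t$ and all $g\in\cal G$. The equality extends to all real $T\ge t$ by continuity in probability, and to all bounded Borel $g$ by the monotone class theorem. $\Box$

\subsection{The closed-loop martingale problem}

Fix a controlled process $(s_t,\pi_t)$. Equip $S$ with the metric
$$\rho(s,s'):=\sum_{k\ge1}2^{-k}\min\{1,|f_k(s)-f_k(s')|\}.$$
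The map $(f_k)_k$ is injective and Borel. By the Lusin--Souslin theorem, $(S,\rho)$ is a Borel space with the same Borel sets as before. Let $P^0\in\M$ be the law of $(s_t)$. Let $\K_0$ be the set of all $R\in\M$ such that
\begin{equation}\label{k0}
E_R\big|E_R(f(X_t)-f(X_u)|\F_u)\big|\le\int_u^tc_f(v)\,dv,\qquad f\in\D,\quad u<t.
\end{equation}

\head{Lemma 6} {\it The set $\K_0$ contains $P^0$ and is compact, stable, equicontinuous and metrizable.}

\head{Proof} By (\ref{mp}), $P^0\in\K_0$. The left side of (\ref{k0}) is the supremum of $E_R(\psi(f(X_t)-f(X_u)))$ over the linear combinations $\psi$ of $\F_u$-measurable product functions with $\|\psi\|\le1$. Hence $\K_0$ is closed.

For a concatenation at $c$, inequality (\ref{k0}) is clear if $t\le c$, and follows from (\ref{cond}) if $c\le u$. If $u<c<t$, split the increment at $c$. Thus $\K_0$ is stable.

For $f=f_k$, the identity $(y-x)^2=y^2-x^2-2x(y-x)$ and (\ref{k0}) give
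$$E_R\big(f(X_t)-f(X_u)\big)^2\le\int_u^t\big(c_{f^2}(v)+2\|f\|c_f(v)\big)\,dv.$$
This implies equicontinuity. Consequently, a law in $\K_0$ is determined by its restriction to rational times. Countably many continuous functions therefore separate the points of the compact set $\K_0$, and so it is metrizable. $\Box$

\medskip
Disintegrating $dt\,\eta_t(ds\times da)$, we find a Markov policy $\varphi$ such that
\begin{equation}\label{dis}
\eta_t(ds\times da)=\varphi(da|t,s)\,\mu_t(ds)\qquad\mbox{for almost all } t.
\end{equation}
On an exceptional null set we use the Borel map from (ii). If the process is driven by a Markov policy, we take that policy. Put $L_tf(s):=\int Gf(s,a)\varphi(da|t,s)$ where the integral converges absolutely, and $L_tf(s):=0$ elsewhere. Then $\mu_t(|L_tf|)\le c_f(t)$ for almost all $t$.

For $R\in\K_0$, $f\in\D$, $u<t$ and an $\F_u$-measurable product function $\psi$, define
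$$H_{u,t}(R;f,\psi):=E_R\big(\psi(f(X_t)-f(X_u))\big)-\int_u^tE_R\big(\psi L_vf(X_v)\big)\,dv.$$
The integrand is measurable in $v$, by continuity in probability and a monotone class argument. For almost every $v$ it is bounded by $\|\psi\|c_f(v)$, and it is continuous in $R$, as one sees by truncating $L_vf$. Since $\K_0$ is metrizable, dominated convergence shows that $H_{u,t}(\cdot;f,\psi)$ is continuous. Let $\K$ be the closed subset of $\K_0$ on which all these functions vanish.

\head{Lemma 7} {\it The set $\K$ is stable and non-empty.}

\head{Proof} Let $R=R_1\otimes_cR_2$ with $R_1,R_2\in\K$. Since $H_{u,t}$ is additive in the interval, we may assume that $t\le c$ or $c\le u$. In the first case $H_{u,t}(R;f,\psi)=H_{u,t}(R_1;f,\psi)=0$. In the second case, write $\psi=\psi_1\psi_2$, where the factors are measurable with respect to $\F_c$ and $\F_{[c,u]}$. Put $g(X_c):=E_{R_1}(\psi_1|X_c)$. By (\ref{cat}), $H_{u,t}(R;f,\psi)=H_{u,t}(R_2;f,g(X_c)\psi_2)=0$. Hence $\K$ is stable.

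By compactness, non-emptiness will follow once we find, for each finite set $\D'\subset\D$, a law in $\K_0$ at which the functions $H$ vanish for all $f\in\D'$. Put
$$Z_t^f:=\int Gf(s_t,a)\,\pi_t(da)-L_tf(s_t),\qquad
\delta(t,h):=\sum_{f\in\D'}E\Big|E\Big(\int_t^{t+h}Z^f_v\,dv\ \Big|\ s_t\Big)\Big|.$$
By (\ref{dis}), $E(Z^f_t|s_t)=0$ for almost all $t$. For these $t$,
$$\delta(t,h)\le\bar\delta(t,h):=\sum_{f\in\D'}\int_0^hE|Z^f_{t+v}-Z^f_t|\,dv.$$
Translations are continuous in $L^1$, so $h^{-1}\int_0^n\bar\delta(t,h)\,dt\to0$ as $h\downarrow0$, for every $n$. This expression is the average over $\sigma\in(0,h)$ of the sum of $\bar\delta(t,h)$ over the points $t=\sigma+kh\le n$. We can therefore choose $0<\sigma_n<h_n<1/n$ such that the points $t_k=\sigma_n+kh_n$ satisfy $\sum_{t_k\le n}\delta(t_k,h_n)\le1/n$.

Let $P^n\in\K_0$ be the law $(\cdots((P^0\otimes_{t_0}P^0)\otimes_{t_1}P^0)\cdots)$, with one concatenation at each $t_k\le n$. Fix $f\in\D'$, $u<t\le n$ and $\psi$. Suppose that $[t_k,t_{k+1}]\subset[u,t]$, and put $g(X_{t_k}):=E_{P^n}(\psi|X_{t_k})$. By (\ref{cat}) and (\ref{mp}),
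$$\big|H_{t_k,t_{k+1}}(P^n;f,\psi)\big|=\Big|E\Big(g(s_{t_k})\int_{t_k}^{t_{k+1}}Z^f_v\,dv\Big)\Big|\le\|\psi\|\,\delta(t_k,h_n).$$
The rest of $[u,t]$ consists of at most two intervals of length at most $h_n$. By (\ref{k0}), each of them contributes at most $2\|\psi\|$ times the integral of $c_f$ over it. Hence $H_{u,t}(P^n;f,\psi)\to0$, and any limit point of $(P^n)$ is as required. $\Box$

\head{Proof of Theorem 1} By Lemmas 6 and 7 and Theorem 2, the set $\K$ contains a Markov law $P$. Under $P$ the coordinate process is continuous in probability. It therefore has a modification $(s_t')$ that is progressively measurable with respect to $(\F_t)$. Put $\pi'_t:=\varphi(\cdot|t,s'_t)$. The law of $s'_t$ is $\mu_t$. By (\ref{dis}), the state-action distributions equal $\eta_t$ for almost all $t$. Finally, Fubini's theorem and the equalities $H_{u,t}(P;f,\psi)=0$ show that (\ref{mp}) is a martingale for $(s'_t,\pi'_t)$. $\Box$

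\section{Stationary optimal policies}

For the existence of an optimal process we need the following assumptions. As usual, $C_0$ denotes the continuous functions vanishing at infinity.
\begin{enumerate}
\item[(W1)] $S$ is locally compact, $A$ is compact and $\mathbb{K}$ is closed.
\item[(W2)] $\D$ is a dense subalgebra of $C_0(S)$, and $G$ is a linear map from $\D$ to $C_0(S\times A)$. Moreover, $Gf(s,a)\le0$ whenever $f(s)=\max f\ge0$.
\item[(W3)] The functions $r_i$, $i\in I_0$, are upper semicontinuous.
\item[(W4)] There are $\chi_n\in\D$ such that $0\le\chi_n\le1$, $\chi_n\to1$ pointwise and $\|G\chi_n\|\to0$.
\end{enumerate}
Condition (W4) rules out explosions. Let $\Omega$ be the Skorokhod space of c\`adl\`ag paths in $S$.

\head{Theorem 3} {\it Assume} (A1)--(A2) {\it and} (W1)--(W4). {\it There is a stationary policy $\varphi^*$ with the following two properties.\\
$(a)$ It drives a controlled process that solves} (CP) {\it and whose state process is Markov.\\
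$(b)$ It drives a controlled process that solves} (CP){\it, has paths in $\Omega$, and is time-homogeneous in the following sense. There is a transition probability $\kappa$ from $S$ to $\Omega$ such that, for almost every $t$, the conditional law of $(s_{t+v})_{v\ge0}$ given $(s_u)_{u\le t}$ is $\kappa(\cdot|s_t)$.}

\medskip
Let $\Q$ be the set of all $Q\in\Pr(\mathbb{K})$ such that
\begin{equation}\label{lp}
\int(\alpha f-Gf)\,dQ=\alpha\mu(f),\qquad f\in\D.
\end{equation}
By (\ref{mp}), every occupancy measure belongs to $\Q$. The converse is the following known result, see Section 5 in Kurtz and Stockbridge (1998), and also Bhatt and Borkar (1996).

\head{Lemma 8} {\it Assume} (W1), (W2) {\it and} (W4). {\it Let $Q\in\Q$ have the form $\varphi(da|s)q(ds)$, where $\varphi$ is a stationary policy. Then $Q$ is the occupancy measure of a controlled process driven by $\varphi$.}

\medskip
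This process may be taken with paths in $\Omega$. Indeed, it has a c\`adl\`ag modification in the one-point compactification of $S$ by Theorem 4.3.6 in Ethier and Kurtz (1986). The sets $\{\chi_n\ge1/2\}$ are compact, and optional stopping gives
\begin{equation}\label{cc}
P\Big(\inf_{t\le T}\chi_n(s_t)<1/2\Big)\le2\big(1-\mu(\chi_n)+T\|G\chi_n\|\big)\to0.
\end{equation}

\head{Lemma 9} {\it Problem} (CP) {\it has an optimal occupancy measure $Q^*=\varphi^*(da|s)q(ds)$ with the following property. If $Lf(s):=\int Gf(s,a)\varphi^*(da|s)$, then the space
$${\cal N}:=\Big\{h\in L^\infty(q):\ \int h\,(\alpha f-Lf)\,dq=0\ \mbox{ for all } f\in\D\Big\}$$
is finite-dimensional.}

\head{Proof} By (\ref{lp}), $\int\chi_n\,dQ\ge\mu(\chi_n)-\|G\chi_n\|/\alpha$ for all $Q\in\Q$. Hence the closed convex set $\Q$ is tight, and so it is weakly compact. By Lemma 8, it is exactly the set of occupancy measures. The functionals $Q\to\int\min\{r_i,l\}\,dQ$ are upper semicontinuous, and by (A1)--(A2) they converge to $J_i$ uniformly as $l\to\infty$. Thus the optimal measures form a non-empty compact convex set. Let $Q^*$ be one of its extreme points. Each $r_i$ is $Q^*$-integrable.

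Suppose that $\dim{\cal N}>m+2$. Then some non-zero $h\in\cal N$ with $|h|\le1$ satisfies $\int h\,dq=0$ and $\int hr_i\,dQ^*=0$ for all $i\in I_0$. The measures $(1\pm h)Q^*$ are distinct and optimal, which contradicts extremality. $\Box$

\head{Proof of Theorem 3} Let $(s_t)$ be the state process given by Lemma 8 for $Q^*$ and $\varphi^*$. Theorem 1 applied to it gives $(a)$. We prove $(b)$ in three steps. Throughout, $\tau$ is an exponential variable with rate $\alpha$, independent of all processes, and $L^p$ means $L^p(q)$.

\smallskip
{\it Step 1: approximation by jump processes.} We use a Yosida-type approximation, in the spirit of Section 4.9 in Ethier and Kurtz (1986). For $\lambda>0$, let $\sigma$ be a further independent exponential variable with rate $\alpha+\lambda$. Let $\nu_\lambda$ be the law of $s_\sigma$. It is equivalent to $q$, the law of $s_\tau$. Let $K_\lambda(\cdot|s)$ be the conditional law of $s_{\tau+\sigma}$ given $s_\tau=s$. The density of $\tau+\sigma$ and the martingale (\ref{mp}) give, respectively,
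\begin{equation}\label{K}
\lambda qK_\lambda+\alpha\nu_\lambda=(\alpha+\lambda)q,\qquad
(\alpha+\lambda)(K_\lambda f-f)=K_\lambda Lf\quad q\mbox{-a.e.},\ f\in\D.
\end{equation}

Let $Y^\lambda$ be the Markov jump process with initial law $\nu_\lambda$, jump rate $\lambda$ and jump kernel $K_\lambda$. By the first identity in (\ref{K}), $Y^\lambda_\tau$ has law $q$. By the second one, its generator sends $f\in\D$ to $\frac{\lambda}{\alpha+\lambda}K_\lambda Lf$. This function is bounded by $\|Gf\|$. It tends to $Lf$ in $L^1$ as $\lambda\to\infty$, because $E|Lf(s_{\tau+\sigma})-Lf(s_\tau)|\to0$ by continuity of translations.

Estimate (\ref{cc}) holds for $Y^\lambda$ with $\nu_\lambda$ in place of $\mu$, and $\nu_\lambda\to\mu$ weakly. By Theorems 3.9.1 and 3.9.4 in Ethier and Kurtz (1986), $Y^\lambda$ converges in law in $\Omega$ to some process $Y$ along a sequence $\lambda\to\infty$. The laws of $Y_0$ and $Y_\tau$ are $\mu$ and $q$. For $Y$ and for every $Y^\lambda$ we have the bound
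$$E\int_0^t|g(Y_v)|\,dv\le\alpha^{-1}e^{\alpha t}\|g\|_{L^1}.$$
It allows us to replace $Lf$ by continuous approximations when passing to the limit. Hence $f(Y_t)-\int_0^tLf(Y_v)\,dv$ is a martingale for each $f\in\D$. Thus $Y$ is driven by $\varphi^*$, has the occupancy measure $Q^*$, and solves (CP).

\smallskip
{\it Step 2: the adjoint resolvents converge strongly.} Let $U_\lambda$ and $W_\lambda$ be the resolvents of $Y^\lambda$ at $\alpha$ and $\alpha+1$, acting on $L^\infty$. Put $V_\lambda:=U_\lambda K_\lambda$. Since $U_\lambda-V_\lambda=({\rm Id}-\alpha U_\lambda)/\lambda$, this difference has norm at most $2/\lambda$. By (\ref{K}),
$$V_\lambda(\alpha f-Lf)=f,\qquad f\in\D.$$

Let $\cal E$ be the annihilator of $\cal N$ in $L^\infty$. It is closed and has finite codimension. By the Hahn--Banach theorem, every $g\in\cal E$ is the $L^1$-limit of functions $g_k=\alpha h_k-Lh_k$ with $h_k\in\D$. Then
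$$\nu_\lambda(|h_k-V_\lambda g|)\le\alpha^{-1}qK_\lambda(|g_k-g|)\le\frac{\alpha+\lambda}{\alpha\lambda}\|g_k-g\|_{L^1}\to0.$$
Thus $h_k\to V_\lambda g$ in $q$-measure. Consequently, for $g\in\cal E$ the function $Vg:=V_\lambda g$ does not depend on $\lambda$. The resolvent identity $W_\lambda({\rm Id}+U_\lambda)=U_\lambda$ now yields
\begin{equation}\label{W}
\|W_\lambda(g+Vg)-Vg\|_{L^\infty}\le4\|g\|_{L^\infty}/\lambda,\qquad g\in{\cal E}.
\end{equation}

The inverse of ${\rm Id}+U_\lambda$ is ${\rm Id}-W_\lambda$, whose norm is at most $2$. Hence ${\rm Id}+V_8$ is invertible, and ${\cal E}':=({\rm Id}+V_8){\cal E}$ is closed and of finite codimension. By (\ref{W}), the restrictions of $W_\lambda$ to ${\cal E}'$ converge in operator norm. Pass to a subsequence along which $W_\lambda h$ converges weakly$^*$ for every $h$ in a finite-dimensional complement of ${\cal E}'$. For each $g\in L^1$, the integrals $\int gW_\lambda h\,dq$ then converge uniformly over the unit ball of $h\in L^\infty$.

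For bounded $g$, define $W_\lambda^*g$ by
$$W^*_\lambda g(Y^\lambda_\tau):=E\Big(\int_0^\tau e^{-(\tau-v)}g(Y^\lambda_v)\,dv\ \Big|\ Y^\lambda_\tau\Big).$$
The Markov property of $Y^\lambda$ gives $\int hW_\lambda^*g\,dq=\int gW_\lambda h\,dq$. It follows that $W^*_\lambda$ is a contraction for both the $L^1$ and $L^\infty$ norms, and that $W_\lambda^*g$ converges in $L^1$ for every bounded $g$.

\smallskip
{\it Step 3: the limit has no memory.} Let $g_1,\ldots,g_k$ be bounded and continuous. Define bounded functionals of $(t,\omega)\in[0,\infty)\times\Omega$ by $B_0:=1$ and
$$B_j(t,\omega):=\int_0^te^{-(t-v)}g_j(\omega_v)B_{j-1}(v,\omega)\,dv.$$
By the Markov property, $E(B_j(\tau,Y^\lambda)|Y^\lambda_\tau)=b_j^\lambda(Y^\lambda_\tau)$, where $b^\lambda_0=1$ and $b_j^\lambda=W^*_\lambda(g_jb^\lambda_{j-1})$. By Step 2 and induction, $b^\lambda_k$ converges in $L^1$ to a bounded function $b_k$. Since $Y^\lambda$ is time-homogeneous,
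$$E\big(B_k(\tau,Y^\lambda)\Phi(Y^\lambda_{\tau+\cdot})\big)=E\big(b^\lambda_k(Y^\lambda_\tau)\Phi(Y^\lambda_{\tau+\cdot})\big)$$
for every bounded continuous $\Phi$ on $\Omega$.

Almost surely $\tau$ is a continuity point of $Y$, and all the variables $Y^\lambda_\tau$ have law $q$. Approximating $b_k$ in $L^1$ by continuous functions, we obtain in the limit
$$E\big(B_k(\tau,Y)\Phi(Y_{\tau+\cdot})\big)=E\big(b_k(Y_\tau)\Phi(Y_{\tau+\cdot})\big).$$
This extends to all bounded Borel $\Phi$. Let $\kappa$ be the conditional law of $Y_{\tau+\cdot}$ given $Y_\tau$, and put $\xi:=\Phi(Y_{\tau+\cdot})-\int\Phi\,d\kappa(\cdot|Y_\tau)$. The variable $\xi$ is a bounded Borel function of $Y_{\tau+\cdot}$ with $E(\xi|Y_\tau)=0$. Hence $E(B_k(\tau,Y)\xi)=0$.

The last equality says that the bounded continuous function
$$F(v_1,\ldots,v_k):=E\Big(\xi\,1_{\{v_1+\cdots+v_k<\tau\}}\prod_{j=1}^kg_j(Y_{\tau-v_j-\cdots-v_k})\Big)$$
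has zero integral against $e^{-v_1-\cdots-v_k}$ on $[0,\infty)^k$. Inserting $l$ copies of the constant function $1$ after $g_j$ multiplies the integrand by $v_j^l/l!$. Thus all derivatives of the Laplace transform of $F$ vanish at $(1,\ldots,1)$, and $F\equiv0$.

The factors multiplying $\xi$ form a multiplicative class that generates $\sigma(\tau,Y_{\cdot\wedge\tau})$. Therefore $E(\xi\,|\,\tau,Y_{\cdot\wedge\tau})=0$. Applying Fubini's theorem with a countable determining family of functions $\Phi$, we obtain $(b)$. $\Box$

\section{Martingales and diffusions with given marginals}

Probability measures $(\mu_t)_{t\ge0}$ on $\R^d$ with finite first moments {\it increase in the convex order} if $t\to\mu_t(g)$ is non-decreasing for every convex $g$. It suffices to check this for convex Lipschitz functions. By the theorem of Strassen (1965), any finitely many of these measures are the marginals of a martingale.

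\head{Theorem 4} {\it Let $d\ge1$. Probability measures $(\mu_t)_{t\ge0}$ on $\R^d$ with finite first moments are the marginals of a Markov martingale if and only if they increase in the convex order.}

\head{Proof} Necessity is Jensen's inequality. For the converse, put $V(x):=\sqrt{1+|x|^2}$ and $\ell(t):=\mu_t(V)-\mu_0(V)$.

Assume first that $\ell$ is continuous. Let $\K$ be the set of all $P\in\M$ under which $(X_t)$ is a martingale. For a product function $\psi$, the map $P\to E_P(\psi X_t)$ is continuous, as one sees by truncating $X_t$. Hence the laws in $\M$ that are martingales along a given finite set of times form a closed set. This set is non-empty by Strassen's theorem, since the remaining coordinates can be taken independent. By Lemma 1, $\K$ is closed and non-empty. By (\ref{cond}) and the tower property, it is stable.

Put $B(x,y):=V(y)-V(x)-\nabla V(x)\cdot(y-x)\ge0$. By strict convexity, for all $l,\epsilon>0$ there is $\gamma>0$ such that $B(x,y)\ge\gamma$ whenever $|x|\le l$ and $|y-x|\ge\epsilon$. Since $\nabla V$ is bounded, $E_PB(X_u,X_t)=\ell(t)-\ell(u)$ for $P\in\K$ and $u<t$. Consequently,
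$$P(|X_t-X_u|\ge\epsilon)\le\frac{\mu_t(V)}{l}+\frac{\ell(t)-\ell(u)}{\gamma}.$$
Thus $\K$ is equicontinuous for $\rho(x,y)=\min\{1,|x-y|\}$, and Theorem 2 gives a Markov martingale.

In the general case we fill in the jumps. The function $(|x|-l)^+$ is convex, so the family $(\mu_t)$ is uniformly integrable on bounded time intervals. Let $\mu_{t-}$ and $\mu_{t+}$ be weak limit points of $\mu_u$ as $u\uparrow t$ and $u\downarrow t$, with $\mu_{0-}:=\mu_0$. For convex Lipschitz $g$, the numbers $\mu_{t\pm}(g)$ are the one-sided limits of $\mu_u(g)$.

Put $z(t):=t+\ell(t)$ and $z(0-):=0$. The intervals $[z(t-),z(t+)]$ partition $[0,\infty)$. Set $\nu_{z(t)}:=\mu_t$. If $z(t-)<z(t)$, define $\nu$ on $[z(t-),z(t)]$ by linear interpolation from $\mu_{t-}$ to $\mu_t$. If $z(t)<z(t+)$, interpolate in the same way from $\mu_t$ to $\mu_{t+}$. The family $(\nu_y)_{y\ge0}$ increases in the convex order. Moreover,
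$$\nu_y(V)-\mu_0(V)=y-t\qquad\mbox{for } y\in[z(t-),z(t+)],$$
and this is a continuous function of $y$. By the first part, there is a Markov martingale $(M_y)$ with marginals $(\nu_y)$. Then $(M_{z(t)})_{t\ge0}$ is a Markov martingale with marginals $(\mu_t)$. $\Box$

\medskip
Next, let $b(t,x)\in\R^d$ and the non-negative definite symmetric matrix $a(t,x)$ be Borel functions on $[0,T]\times\R^d$. Put $L_tf:=b\cdot\nabla f+\frac12{\rm tr}(a\nabla^2f)$.

\head{Corollary 2} {\it Let $(\mu_t)_{t\le T}$ be a weakly continuous family in $\Pr(\R^d)$ such that
$$\int_0^T\!\!\int(|a|+|b|)\,d\mu_t\,dt<\infty,\qquad \mu_t(f)=\mu_0(f)+\int_0^t\mu_v(L_vf)\,dv$$
for all $f\in C_c^\infty(\R^d)$ and $t\le T$. Then the martingale problem for $(L_t)$ has a Markov solution with continuous paths and marginals $(\mu_t)$.}

\head{Proof} Under these hypotheses, Theorem 2.5 in Trevisan (2016) gives a continuous solution with marginals $(\mu_t)$. Regard it as a controlled process with $\D=C_c^\infty(\R^d)$ whose action is the pair $(b,a)$, and let the action be zero after $T$. Theorem 1 gives a Markov solution $(X_t)$ with the same marginals. It remains to regularize its paths.

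Let $\chi\in\D$ satisfy $0\le\chi\le1$ and $\chi=1$ near the origin, and put $\chi_n(x):=\chi(x/n)$. Then $\int_0^T\mu_t(|L_t\chi_n|)\,dt\to0$. As in (\ref{cc}), the paths restricted to rational times are almost surely bounded. Regularization of the martingales (\ref{mp}) and continuity in probability now give a c\`adl\`ag modification.

For $f\in\D$ put $F_t:=f(X_t)$. The martingale property for $f,f^2,f^3,f^4$ yields
$$E(F_t-F_u)^4=E\int_u^t\Big(4(F_v-F_u)^3L_vf(X_v)+6(F_v-F_u)^2(\nabla f\cdot a\nabla f)(v,X_v)\Big)dv.$$
Sum this over a partition of $[0,T]$ and let the mesh tend to zero. The right side tends to zero by dominated convergence. By Fatou's lemma $F$ has no jumps. Hence $X$ has none. $\Box$

\medskip
The case $a=0$ gives a Markov representation for solutions of the continuity equation in every dimension. Further, the marginals of an It\^o process with integrable drift and covariance satisfy the hypotheses of Corollary 2, with $b$ and $a$ the conditional expectations of these coefficients given the current state. Hence the mimicking process of Gy\"ongy (1986) and Brunick and Shreve (2013) for such marginals can be chosen Markov, without any ellipticity.

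\section{Examples and additional remarks}

In the first two examples $S=\R$, $A=[-1,1]$, $\D=C_c^\infty(\R)$ and $Gf(s,a)=af'(s)$, so that the action is the velocity. By $\xi$ we denote a fair random sign.

\head{Example 1} The process $s_t=\xi(1-t)$ is driven by the Markov policy choosing the action ${\rm sign}(s)\,{\rm sign}(t-1)$. It is not Markov, because $s_1=0$ and $s_2=-s_0$. Here one concatenation, at $t=1$, removes the memory. If the two paths meet at all points of a Cantor set of times, no finite number of concatenations is enough.

\head{Example 2} Let $\mu=\delta_0$, $r_0=|s|$, $r_1=s$, $r_2=-s$ and $d_1=d_2=0$. The assumptions of Theorem 3 hold with $w=1+|s|$. Every state process has a modification with $1$-Lipschitz paths, so the only optimal law is that of $s_t=\xi t$. It is Markov. However, $\xi$ is $\F_{0+}$-measurable and $s_0=0$. Hence no optimal process is Markov with respect to the right-continuous filtration $(\F_{t+})$.

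\head{Example 3} Let $S=\R^d$, let $A$ be compact, and consider the controlled diffusion with
$$Gf=b\cdot\nabla f+\tfrac12{\rm tr}(\sigma\sigma^\top\nabla^2f),\qquad f\in\D=C_c^\infty(\R^d).$$
Assume only that $b(s,a)$ and $\sigma(s,a)$ are continuous and grow at most linearly in $s$, uniformly in $a$. Degenerate noise and square-root coefficients, which are common in growth and investment models, are allowed. Conditions (W1) and (W2) are clear. Condition (W4) holds with $\chi_n(s)=\chi(n^{-1}\log(1+|s|^2))$, where $\chi$ is a smooth cut-off function.

Let the $r_i$ be upper semicontinuous and bounded above by $w=C(1+|s|^2)^p$, where $C\ge1$ and $p>0$. Suppose that, for some $p'>p$ and $\gamma<\alpha$, the function $V=(1+|s|^2)^{p'}$ satisfies $\mu(V)<\infty$ and $GV\le\gamma V$. It\^o's formula and Fatou's lemma give $\int V\,dQ\le\alpha\mu(V)/(\alpha-\gamma)$ for all occupancy measures. This implies (A2), so Theorem 3 applies.

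\head{Remark 2} Example 2 shows that the natural filtration in Theorems 1--3 cannot be replaced by its right-continuous version at all times. The same applies to Theorem 4. The non-existence example in $\R^4$ of Pammer, Robinson and Schachermayer (2022) concerns the Markov property for the right-continuous filtration, which fails there at time zero. It does not contradict Theorem 4.

\head{Remark 3} The two optimal processes in Theorem 3 may differ. We have not proved that one process can be time-homogeneous and Markov at every time. Part $(b)$ also uses the finiteness of the number of constraints, through Lemma 9. Whether an arbitrary occupancy measure is generated by a time-homogeneous Markov process is left open.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Bhatt, A.G., Borkar, V.S. (1996). Occupation measures for controlled Markov processes: characterization and optimality. {\it Ann. Probab.} 24, 1531--1562.
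\item Borkar, V.S. (1988). A convex analytic approach to Markov decision processes. {\it Probab. Theory Related Fields} 78, 583--602.
\item Borkar, V.S. (1991). On extremal solutions to stochastic control problems. {\it Appl. Math. Optim.} 24, 317--330.
\item Boubel, C., Juillet, N. (2022). The Markov-quantile process attached to a family of marginals. {\it J. \'Ec. polytech. Math.} 9, 1--62.
\item Brunick, G., Shreve, S. (2013). Mimicking an It\^o process by a solution of a stochastic differential equation. {\it Ann. Appl. Probab.} 23, 1584--1628.
\item Derman, C., Strauch, R.E. (1966). A note on memoryless rules for controlling sequential control processes. {\it Ann. Math. Statist.} 37, 276--278.
\item Doob, J.L. (1968). Generalized sweeping-out and probability. {\it J. Funct. Anal.} 2, 207--225.
\item Dufour, F., Prieto-Rumeau, T. (2025). Absorbing Markov decision processes: geometric properties and sufficiency of finite mixtures of deterministic policies. arXiv:2512.17511.
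\item El Karoui, N., Nguyen, D.H., Jeanblanc-Picqu\'e, M. (1987). Compactification methods in the control of degenerate diffusions: existence of an optimal control. {\it Stochastics} 20, 169--219.
\item Ellis, R. (1958). Distal transformation groups. {\it Pacific J. Math.} 8, 401--405.
\item Ethier, S.N., Kurtz, T.G. (1986). {\it Markov Processes: Characterization and Convergence.} Wiley, New York.
\item Feinberg, E.A., Ja\'skiewicz, A., Nowak, A.S. (2020). Constrained discounted Markov decision processes with Borel state spaces. {\it Automatica} 111, 108582.
\item Feinberg, E.A., Mandava, M., Shiryaev, A.N. (2022). Sufficiency of Markov policies for continuous-time jump Markov decision processes. {\it Math. Oper. Res.} 47, 1266--1286.
\item Feinberg, E.A., Piunovskiy, A.B. (2019). Sufficiency of deterministic policies for atomless discounted and uniformly absorbing MDPs with multiple criteria. {\it SIAM J. Control Optim.} 57, 163--191.
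\item Gy\"ongy, I. (1986). Mimicking the one-dimensional marginal distributions of processes having an It\^o differential. {\it Probab. Theory Related Fields} 71, 501--516.
\item Hirsch, F., Roynette, B. (2013). On $\R^d$-valued peacocks. {\it ESAIM Probab. Stat.} 17, 444--454.
\item Kellerer, H.G. (1972). Markov-Komposition und eine Anwendung auf Martingale. {\it Math. Ann.} 198, 99--122.
\item Krylov, N.V. (1973). On the selection of a Markov process from a system of processes and the construction of quasi-diffusion processes. {\it Math. USSR Izv.} 7, 691--709.
\item Kurtz, T.G., Stockbridge, R.H. (1998). Existence of Markov controls and characterization of optimal Markov controls. {\it SIAM J. Control Optim.} 36, 609--653.
\item Pammer, G., Robinson, B.A., Schachermayer, W. (2022). A regularized Kellerer theorem in arbitrary dimension. arXiv:2210.13847.
\item Piunovskiy, A., Zhang, Y. (2023). Extreme occupation measures in Markov decision processes with a cemetery. arXiv:2307.03158.
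\item Strassen, V. (1965). The existence of probability measures with given marginals. {\it Ann. Math. Statist.} 36, 423--439.
\item Trevisan, D. (2016). Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. {\it Electron. J. Probab.} 21, no. 22.
\end{list}}

\end{document}
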